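\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{coralpha}[thmalpha]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Arf}{Arf}
\DeclareMathOperator{\ks}{ks}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{Simply connected open 4-manifolds and their mapping class groups}
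\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give complete homeomorphism invariants for simply connected open 4-manifolds that are simply connected at infinity, and we compute their topological mapping class groups. The second homology may have infinite rank, and the space of ends is arbitrary. For manifolds with one end, the results extend the theorems of Freedman, Perron, and Quinn to all unimodular forms of countable rank.
\end{abstract}

\maketitle

\section{Introduction}

A 4-manifold $M$ without boundary is \emph{simply connected at infinity} if each compact set $K$ lies in a compact set $L$ such that all loops in $M\sm L$ contract in $M\sm K$. Any number of ends is allowed. We call an oriented topological 4-manifold \emph{admissible} if it is open, simply connected, and simply connected at infinity. Examples are connected sums of closed simply connected 4-manifolds along an infinite locally finite tree, and universal covers of closed 4-manifolds with fundamental group $\Z^n$, $n\geq 3$. We classify admissible manifolds and compute their \emph{mapping class groups} $\pi_0\Homeo^+(M)$, the groups of isotopy classes of orientation preserving homeomorphisms.

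Closed simply connected 4-manifolds were classified by Freedman~\cite{F}, and their homeomorphisms were classified up to isotopy by Perron~\cite{P} and Quinn~\cite{Q} (see also~\cite{GGHKP}). For compact manifolds with boundary the corresponding results are due to Boyer~\cite{B} and to Orson--Powell~\cite{OP}, the latter building on Saeki~\cite{S}. For recent progress with nontrivial fundamental group, see~\cite{Cha}. Among open manifolds, Freedman characterised $\R^4$ and $S^3\times\R$, and tame ends are treated in~\cite[\S11.9]{FQ}. Tameness forces the homology to be finitely generated. For manifolds of infinite type there is the Ker\'ekj\'art\'o--Richards theorem in dimension two~\cite{R} and proper surgery in high dimensions~\cite{T}. We know of no earlier classification, either of the manifolds or of their homeomorphisms, when $H_2(M^4)$ has infinite rank. The problem cannot be reduced to the closed case by cutting along 3-spheres; see Corollary~\ref{corF}.

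Let $\lambda$ be a symmetric bilinear form on a countable free abelian group $H$. We call $\lambda$ \emph{unimodular} if the adjoint $H/pH\to\Hom(H,\Z/p)$ is injective for each prime $p$. In finite rank this is the usual notion. A vector $c\in H$ is \emph{characteristic} if $\lambda(c,x)\equiv\lambda(x,x)\bmod 2$ for all $x$. In infinite rank there need not be one. If the intersection form $\lambda_M$ of an admissible manifold has a characteristic vector $c$, there is a \emph{Rochlin invariant} $\rho(M)\in\Z/16$ with $\rho(M)\equiv\lambda_M(c,c)\bmod 8$ (Section~\ref{sec:rho}). It is zero when $\lambda_M$ is even. For a punctured closed manifold $X$ it equals $\sigma(X)+8\ks(X)$.

\begin{thmalpha}\label{thmA}
The intersection form of an admissible 4-manifold is unimodular. Conversely, let $\lambda$ be a unimodular form of finite or countably infinite rank.
\begin{enumerate}
\item If $\lambda$ is even or has no characteristic vector, then up to homeomorphism exactly one one-ended admissible manifold has intersection form $\lambda$.
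\item Otherwise there are exactly two, and they are distinguished by $\rho$.
\end{enumerate}
If $M$ and $M'$ are one-ended and admissible, with $\rho(M)=\rho(M')$ when these are defined, then every isometry $H_2(M)\to H_2(M')$ is induced by a homeomorphism.
\end{thmalpha}

\begin{thmalpha}\label{thmB}
For a one-ended admissible 4-manifold $M$, the action on homology is an isomorphism $\pi_0\Homeo^+(M)\xrightarrow{\cong}\Aut(H_2(M),\lambda_M)$.
\end{thmalpha}

With several ends we must record where the homology accumulates. Let $E_M$ be the space of ends. For $U\subseteq M$, let $H(U)$ be the image of $H_2(U)\to H_2(M)$. Each $e\in E_M$ defines a group topology $\tau_e$ on $H_2(M)$, in which the subgroups $H(U)$, for $U$ a neighbourhood of $e$, are a basis at~$0$. An \emph{isomorphism of invariants} from $M$ to $M'$ is a pair $(h,\varphi)$, consisting of a homeomorphism $h\colon E_M\to E_{M'}$ and an isometry $\varphi\colon H_2(M)\to H_2(M')$ that takes $\tau_e$ to $\tau_{h(e)}$ for every $e$.

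\begin{thmalpha}\label{thmC}
Let $M$ and $M'$ be admissible 4-manifolds. An isomorphism of invariants from $M$ to $M'$ is induced by a homeomorphism if and only if either $\lambda_M$ has no characteristic vector or $\rho(M)=\rho(M')$.
\end{thmalpha}

A homeomorphism acting trivially on homology and on ends can still move the Kirby--Siebenmann invariant from one end to another. Call an end \emph{spin} if it has a spin neighbourhood. Let $\mathcal{F}(M)$ be the group of finitely additive functions $\mu$, from the clopen subsets of $E_M$ to $\Z/2$, such that $\mu(E_M)=0$ and $\mu(Z)=0$ whenever $Z$ consists of spin ends. Let $\mathcal{A}(M)$ be the group of isomorphisms of invariants from $M$ to itself.

\begin{thmalpha}\label{thmD}
For every admissible 4-manifold $M$ there is an exact sequence
\[
1\to\mathcal{F}(M)\to\pi_0\Homeo^+(M)\to\mathcal{A}(M)\to 1.
\]
The kernel is identified with $\mathcal{F}(M)$ by the Kirby--Siebenmann flux of Section~\ref{sec:flux}.
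\end{thmalpha}

Here is the plan of the proofs. We realise a form of infinite rank by an open handlebody $B$ with one 0-handle and infinitely many 2-handles. The disc embedding theorem embeds $B$, one handle at a time, in any admissible $M$ with the same invariants. We have no control over this embedding at infinity, but none is needed. If $M$ has one end, then $M\times[0,1)\cup B\times\{1\}$ is automatically a proper $h$-cobordism. A cobordism of this shape was used by Freedman, following an idea of Siebenmann, to recognise $\R^4$. To pass to arbitrary ends we drill out trees, which leaves finitely many ends and does not change $H_2$. We then take a limit, using Boyer's theorem at each stage. Isotopies are also built as limits. Here the input is the theorem of Orson--Powell, which we need for manifolds with disconnected boundary.

Unlike Theorem~\ref{thmA}, Theorem~\ref{thmC} does not describe the range of the invariants. We leave this open.

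\begin{question}
Which families of topologies $(\tau_e)$ on a given unimodular form arise from admissible manifolds with more than one end?
\end{question}

We now describe three consequences, which are proved in Section~\ref{sec:applications}.

\subsection{Diffeomorphisms}

The flux is an obstruction to smoothing. It plays the part of the Casson--Sullivan invariant, which Galvin~\cite{G} studied for compact 4-manifolds.

\begin{coralpha}\label{corE}
Give an admissible $M$ any smooth structure. A diffeomorphism that acts trivially on $H_2(M)$ and $E_M$ is topologically isotopic to the identity. Thus no nontrivial element of $\mathcal{F}(M)$ is represented by a diffeomorphism.
\end{coralpha}

For instance, $\mathcal{F}(M)\cong\Z/2$ for the two-ended connected sum of copies of $\CP^2$ along a line.

\subsection{Manifolds that are not connected sums}

Anderson--Kronheimer--LeBrun~\cite{AKL} constructed a complete Ricci-flat K\"ahler 4-manifold $M_\infty$ that retracts onto a half-infinite chain of $(-2)$-spheres.

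\begin{coralpha}\label{corF}
The manifold $M_\infty$ is admissible and has no closed connected summand other than $S^4$. Its mapping class group is $\Z/2\times\Sym(\mathbb{N})$, where $\Sym(\mathbb{N})$ is the group of all permutations of $\mathbb{N}$.
\end{coralpha}

\subsection{Universal covers}

Write $\#^\infty X$ for the connected sum of $\R^4$ with copies of $X$ along an infinite locally finite family of balls.

\begin{coralpha}\label{corG}
Let $X$ be a closed 4-manifold whose universal cover $\widetilde X$ is one-ended and simply connected at infinity. If the intersection form of $\widetilde X$ is indefinite, then $\widetilde X$ is homeomorphic to $\#^\infty(S^2\times S^2)$ or to $\#^\infty(\CP^2\#\overline{\CP}{}^2)$.
\end{coralpha}

\subsection*{Organisation}
Section~\ref{sec:invariants} defines the invariants. Section~\ref{sec:oneend} states the main embedding theorem and deduces Theorem~\ref{thmA}. The embedding theorem is proved in Section~\ref{sec:embedding}. Section~\ref{sec:compact} adapts the compact theory to our setting. Theorem~\ref{thmC} is proved in Section~\ref{sec:ends}, and Theorems~\ref{thmB} and~\ref{thmD} in Section~\ref{sec:isotopy}.

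\section{Conventions and definitions of invariants}\label{sec:invariants}

All 4-manifolds are topological, second countable, and oriented. Homeomorphisms preserve orientation unless we say otherwise, and simply connected spaces are connected. Coefficients are integral unless shown, and $P^*=\Hom(P,\Z)$.

A \emph{region} in $M$ is a closed subset that is a codimension zero submanifold with compact, locally flat boundary. For regions $W\subseteq V$, put $V-W:=V\sm\Int W$. For $x\in H_2(M)$, let $x_V$ be its image in $H_2(M,M-V)\cong H_2(V,\partial V)$. Then $\lambda_M(x,a)=x_V\cdot a$ for $a\in H_2(V)$.

We use the following standard facts from~\cite[Chapters 8--10]{FQ}. Connected open 4-manifolds are smoothable. Locally flat submanifolds of 4-manifolds have normal bundles. Homology 3-spheres bound compact contractible 4-manifolds. The invariant $\ks\in\Z/2$ of compact 4-manifolds is additive under gluing along boundaries, and vanishes for smooth manifolds. The manifold $*\CP^2$ has the form of $\CP^2$ and has $\ks=1$. Recall also that every closed, connected, oriented 3-manifold bounds a compact simply connected 4-manifold.

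\subsection{Unimodular forms}

\begin{lemma}\label{lem:algebra}
Let $(H,\lambda)$ be unimodular and let $P\subseteq H$ be a direct summand of finite rank. Then the adjoint $H\to P^*$ is onto, and $P^{\perp\perp}=P$.
\end{lemma}

\begin{proof}
A proper subgroup of $P^*$ is annihilated, for some prime $p$, by a nonzero element of $P/pP\subseteq H/pH$. This proves surjectivity. If $x\notin P$, choose a finite rank summand $P'$ containing $P$ and $x$, and a functional on $P'$ that vanishes on $P$ but not on $x$. By the first part it is represented by some $y\in P^\perp$, so $x\notin P^{\perp\perp}$.
\end{proof}

\begin{lemma}\label{lem:unimodular}
If $M$ is admissible, then $H_2(M)$ is countable and free, and $\lambda_M$ is unimodular.
\end{lemma}

\begin{proof}
For $R=\Z$ or $\Z/p$, Poincar\'e duality identifies the adjoint $H_2(M)\otimes R\to\Hom(H_2(M),R)$ with $H^2_c(M;R)\to H^2(M;R)$. The kernel is a quotient of $\varinjlim_K H^1(M\sm K;R)$, which is zero by simple connectivity at infinity. Taking $R=\Z$, the countable group $H_2(M)$ embeds in a countable product of copies of $\Z$. It is therefore free, by Specker's theorem. Taking $R=\Z/p$ gives unimodularity.
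\end{proof}

\begin{lemma}\label{lem:split}
Let $V$ be a region in an admissible $M$, with $H_1(M-V)=0$.
\begin{enumerate}
\item The map $x\mapsto x_V$ is onto $H_2(V,\partial V)$, and has kernel $H(M-V)$.
\item The map $H_2(V)\to H_2(M)$ is injective, with torsion-free cokernel.
\item If $V$ is compact and $H_1(V)=0$, then $H_2(V,\partial V)=H_2(V)^*$, and the subgroups $H_2(V)$ and $H(M-V)$ are each other's orthogonal complements.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the exact sequence of $(M,M-V)$. For (2), let $R=\Z$ or $\Z/p$. By Mayer--Vietoris, a class in $H_2(V;R)$ that dies in $M$ comes from some $y\in H_2(\partial V;R)$ that dies in $M-V$. Every loop in $\partial V$ bounds in $M-V$, so $y$ has zero intersection in $\partial V$ with every loop. By duality, $y=0$. Thus $H_2(V;R)\to H_2(M;R)$ is injective for all these $R$, which gives (2). In (3), $H_2(V)$ is a finite rank summand by (2). Now apply duality, (1), and Lemma~\ref{lem:algebra}.
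\end{proof}

In the situation of (2) we regard $H_2(V)$ as a subgroup of $H_2(M)$.

\subsection{The Rochlin invariant}\label{sec:rho}

Let $M$ be admissible. By Wu's formula, $\lambda_M$ has a characteristic vector exactly when $w_2(M)$ comes from $H^2_c(M;\Z/2)$. This happens exactly when all ends are spin. Assume this, and represent a characteristic vector by a closed, oriented, locally flat surface $\Sigma$. Since $H^1(M;\Z/2)=0$, there is a unique spin structure on $M\sm\Sigma$ that extends over no component of $\Sigma$. Its restriction near $\Sigma$ determines the usual invariant $\Arf(\Sigma)\in\Z/2$~\cite{FK,KT}. Define
\[
\rho(M):=\Sigma\cdot\Sigma+8\Arf(\Sigma)\in\Z/16.
\]
For a surface with such a spin structure on its complement in a closed 4-manifold $X$, the topological form of Rochlin's theorem~\cite[\S\S6,\,9]{KT} says that the right hand side is $\sigma(X)+8\ks(X)$.

\begin{lemma}
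The value $\rho(M)$ is independent of the characteristic vector and of $\Sigma$.
\end{lemma}

\begin{proof}
Let $\Sigma$ and $\Sigma'$ be two choices. By simple connectivity at infinity, the two spin structures are isomorphic outside a compact set. Choose a compact region $K$ whose interior contains this set and both surfaces. Glue a spin null-bordism to $\partial K$, obtaining a closed manifold $X$. Both values equal $\sigma(X)+8\ks(X)$.
\end{proof}

Three properties follow from the definition. First,
\begin{equation}\label{eq:rho}
\rho(M\#\CP^2)=\rho(M)+1,\qquad \rho(M\#{*\CP^2})=\rho(M)+9 .
\end{equation}
Second, if $M_0\subseteq M$ is open and admissible and $H_2(M_0)\to H_2(M)$ is onto, then $\rho(M_0)=\rho(M)$, because $\Sigma$ can be chosen in $M_0$. Third, suppose $M$ contains the $k$-trace of a knot $J$, and the generator of its second homology is characteristic in $M$. Capping off a Seifert surface gives $\rho(M)=k+8\Arf(J)$.

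\subsection{The Kirby--Siebenmann flux}\label{sec:flux}

Let $V$ and $V'$ be regions of $M$ with the same set of ends. Choose a region $W\subseteq\Int V\cap\Int V'$ that also has this set of ends, and put
\[
\delta(V,V'):=\ks(V-W)+\ks(V'-W)\in\Z/2.
\]
By additivity of $\ks$, this does not depend on $W$, and $\delta(V,V'')=\delta(V,V')+\delta(V',V'')$. Applying a homeomorphism of $M$ to both regions does not change $\delta$.

Suppose that $f\in\Homeo^+(M)$ fixes every end. For a clopen set $Z\subseteq E_M$, choose a region $V$ with set of ends $Z$, and define the \emph{flux} of $f$ by $\kappa_f(Z):=\delta(V,f(V))$. The properties of $\delta$ show that this is independent of $V$, that it is additive in $Z$, that $\kappa_f(E_M)=0$, and that $\kappa_{fg}=\kappa_f+\kappa_g$.

Suppose $f$ is isotopic to the identity. By isotopy extension~\cite{EK}, some compactly supported homeomorphism $k$ agrees with $f$ near $\partial V$. Then $f(V)=k(V)$, and $k$ takes $V-W$ to $k(V)-W$ for small $W$. So $\kappa_f=0$, and hence the flux is an isotopy invariant.

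\section{The main embedding theorem and proof of Theorem~\ref{thmA}}\label{sec:oneend}

In this section we construct model handlebodies and state the embedding theorem. Assuming that theorem, we then prove Theorem~\ref{thmA}.

\subsection{Model handlebodies}

\begin{lemma}\label{lem:handles}
Let $V$ be a simply connected 4-manifold with compact connected boundary. Let $z_1,\dots,z_k\in H_2(V,\partial V)$, let $\gamma_i\subseteq\partial V$ be a loop representing $\partial z_i$, and let $(b_{ij})$ be a symmetric integer matrix. One can attach 2-handles along knots homotopic to the $\gamma_i$ so that the second homology becomes $H_2(V)\oplus\langle x_1,\dots,x_k\rangle$, where $x_i\cdot x_j=b_{ij}$ and $x_i\cdot a=z_i\cdot a$ for $a\in H_2(V)$.
\end{lemma}

\begin{proof}
Start with any framed link in these homotopy classes. Represent $z_i$ by a chain bounded by the $i$th component, and close it up with the core of the handle to define $x_i$. This gives the splitting and the formula for $x_i\cdot a$. Adding a clasp of either sign between components $i$ and $j$ changes $x_i\cdot x_j$ by $\pm1$ and fixes the other off-diagonal entries. Once these are correct, adjust the diagonal by changing the framings.
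\end{proof}

\begin{definition}\label{def:model}
A \emph{model} for a unimodular form $(H,\lambda)$ consists of a basis $x_1,x_2,\dots$ of $H$, a sequence $D^4=B_0\subseteq B_1\subseteq\cdots$, and compatible isometries $H_2(B_n)\cong P_n:=\langle x_1,\dots,x_n\rangle$. Each $B_n$ is obtained from $B_{n-1}$ by attaching a collar and one 2-handle. We require the following.
\begin{enumerate}
\item If $\lambda$ is odd and has a characteristic vector, then $x_1$ is characteristic, and the first handle is attached along a knot $J$ that is the unknot or a fixed trefoil. We call $\lambda(x_1,x_1)+8\Arf(J)\in\Z/16$ the Rochlin invariant of the model. For even $\lambda$ we define it to be zero.
\item If $H$ has infinite rank, there are $n_0<n_1<\cdots$ such that each $B_{n_{i+1}}-B_{n_i}$ is simply connected.
\end{enumerate}
\end{definition}

In infinite rank, (2) implies that $B:=\bigcup B_n$ is a one-ended admissible manifold with form $\lambda$. By Section~\ref{sec:rho}, $\rho(B)$ is the Rochlin invariant of the model whenever it is defined.

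\begin{proposition}\label{prop:model}
Every unimodular form has a model. In case (1), either choice of $J$ is possible.
\end{proposition}

\begin{proof}
In case (1) a characteristic vector is not divisible by $2$. Dividing it by an odd integer gives a primitive one, which we take as $x_1$. Attach the first handle along $J$ with framing $\lambda(x_1,x_1)$. In general $H_2(B_n,\partial B_n)=P_n^*$. So by Lemma~\ref{lem:handles} we can realise any $x_{n+1}$ for which $P_n\oplus\langle x_{n+1}\rangle$ is a summand. This settles the case of finite rank.

Suppose the rank is infinite. Enumerate $H$, and suppose $B_n$ has been constructed, with $n=n_i$. By Lemma~\ref{lem:algebra}, we can attach handles to reach a summand $P_m$ that contains the $i$th element of $H$ and maps onto $P_n^*$. Put $L=B_m-B_n$. The exact sequence
\[
H_2(B_m)\to H_2(B_m,L)=P_n^*\to H_1(L)\to H_1(B_m)=0
\]
shows that $\pi_1(L)$ is perfect. It is also finitely generated.

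Since $L$ is built on $\partial B_m$ using only 2-handles, $\pi_1(\partial B_m)\to\pi_1(L)$ is onto. The commutator subgroup of $\pi_1(\partial B_m)$ therefore also maps onto $\pi_1(L)$. Hence each class in $H_1(\partial B_m)$ contains a loop that maps to any chosen element of $\pi_1(L)$. We can thus attach the handle for a new basis vector $x_{m+1}$ so that it kills a chosen generator of $\pi_1(L)$. The enlarged $L$ still has perfect fundamental group, so we can repeat this. As the rank is infinite, new basis vectors are always available. After finitely many steps $L$ is simply connected, and this defines $n_{i+1}$.
\end{proof}

\subsection{The main embedding theorem}

\begin{theorem}\label{thm:embedding}
Let $M$ be admissible. Take a model for $(H_2(M),\lambda_M)$, with Rochlin invariant $\rho(M)$ if this is defined. Then there are compatible embeddings of the $B_n$ as regions of $M$, inducing the inclusions $P_n\subseteq H_2(M)$, such that each $M-B_n$ is simply connected.
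\end{theorem}

A suitable model always exists by Proposition~\ref{prop:model}, since $\rho(M)\equiv\lambda_M(x_1,x_1)\bmod 8$ in case (1) of Definition~\ref{def:model}.

\subsection{The proof of Theorem~\ref{thmA}}

We need two results from the proper category. We use them only for spaces with one end.

\begin{theorem}\label{thm:proper}
\begin{enumerate}
\item \textup{(Proper Whitehead theorem~\cite{FTW}.)} Consider a proper map between one-ended, finite dimensional, locally finite complexes, both simply connected and simply connected at infinity. If it induces isomorphisms on $H_*$ and on $H^*_c$, it is a proper homotopy equivalence.
\item \textup{(Freedman~\cite[Theorem 10.3]{F}.)} A smooth 5-dimensional proper $h$-cobordism that is one-ended, simply connected, and simply connected at infinity is homeomorphic to a product.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:hcob}
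In Theorem~\ref{thm:embedding}, suppose that $M$ has one end and $H_2(M)$ has infinite rank. Then there is a homeomorphism $B\to M$ inducing the given identification $H_2(B)=H_2(M)$.
\end{proposition}

\begin{proof}
The embeddings identify $B$ with an open subset of $M$. Both manifolds are simply connected and one-ended, so $H_3\cong H^1_c=0$ for both. Thus $B\to M$ is a homology equivalence, and so a homotopy equivalence. Smooth $M$, and consider the open subset
\[
W:=(M\times[0,1))\cup(B\times\{1\})\subseteq M\times[0,1].
\]
It is a smooth 5-manifold with boundary $M\sqcup B$, and both boundary inclusions are homotopy equivalences. By duality $H^*_c(W,M)\cong H_{5-*}(W,B)=0$, and likewise $H_c^*(W,B)=0$.

Every compact subset of $W$ lies in a set
\[
Z=(K\times[0,t])\cup(B_n\times[0,1]),
\]
with $t<1$ and $K\supseteq B_n$ compact. To see this, choose $n$ so that $\Int B_n$ contains the part at level $1$. What remains outside $\Int B_n\times[0,1]$ is compact and misses level $1$. Now fix $t'\in(t,1)$. Moving the second coordinate linearly to $t'$ deformation retracts $W\sm Z$ onto $(M\sm B_n)\times\{t'\}$, which is simply connected. Hence $W$ is one-ended and simply connected at infinity.

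By Theorem~\ref{thm:proper}, $W$ is a proper $h$-cobordism, and so a product. The resulting homeomorphism $B\to M$ is homotopic to the inclusion. It preserves the nonzero intersection form, so it preserves orientation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
The first assertion is Lemma~\ref{lem:unimodular}.

In infinite rank, Proposition~\ref{prop:model} gives existence, with both possible values of $\rho$ in case (2). Given an isometry $\varphi\colon H_2(M)\to H_2(M')$ as in the statement, choose a model for $M$ with the correct Rochlin invariant. Via $\varphi$ it is also one for $M'$. Proposition~\ref{prop:hcob} gives homeomorphisms $M\leftarrow B\to M'$, whose composite induces $\varphi$.

Now let $M$ be one-ended with $H_2(M)$ of finite rank $n$, and embed $B_n$ by Theorem~\ref{thm:embedding}. The boundary of $B_n$ is a homology sphere. The region $M-B_n$ is simply connected, and has $H_2=0$ by Lemma~\ref{lem:split}. Capping it off with a contractible manifold gives a contractible open manifold that is simply connected at infinity. This is $\R^4$, by~\cite[Corollary 1.2]{F}. So the end of $M$ is $S^3\times[0,\infty)$, and $M$ is a punctured closed manifold $X$, with $\rho(M)=\sigma(X)+8\ks(X)$. The theorem is then Freedman's~\cite[Theorem 1.5 and Addendum]{F}.
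\end{proof}

\section{Proof of the main embedding theorem}\label{sec:embedding}

The following form of the disc embedding theorem is due to Freedman and Quinn~\cite[5.1B, 10.5]{FQ}. For this formulation, in which $U$ may be noncompact, see~\cite[Theorems 1.2 and 1.6]{KPRT}.

\begin{theorem}\label{thm:disc}
Let $U$ be a simply connected 4-manifold. Let $D$ be a generically immersed disc in $U$, bounded by a knot in $\partial U$, whose double points have signed count zero. Suppose that $a\cdot D=1$ for some $a\in H_2(U)$, and that one of the following holds.
\begin{enumerate}
\item The number $a\cdot a$ is even.
\item The double points are paired by framed Whitney discs with disjointly embedded boundaries, whose interiors meet $D$ transversely in an even total number of points.
\end{enumerate}
Then $D$ is homotopic rel.\ boundary to a locally flat disc with a geometrically dual sphere, and hence with simply connected complement.
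\end{theorem}

Here $a$ is spherical by the Hurewicz theorem, and in case (1) it is represented by a framed immersed sphere. The signed count of double points of $D$ can always be made zero by adding cusps.

\begin{proof}[Proof of Theorem~\ref{thm:embedding}]
Write $H=H_2(M)$ and $\lambda=\lambda_M$. Take $B_0$ to be a standard ball. Suppose $B_n$ has been embedded, and extend the embedding over a collar. Let $U$ be the complementary region. It is simply connected, and $H_2(U)=P_n^\perp$ by Lemma~\ref{lem:split}. Let $\gamma\subseteq\partial U$ be the next attaching circle. In the model, $x_{n+1}$ is the sum of the core of the handle and a 2-chain $S$ in $B_n$ and its collar.

Choose a map of a disc $D$ to $U$ with boundary $\gamma$. The classes $[D+S]$ and $x_{n+1}$ have the same pairing with $P_n$, namely that given by $S$. Their difference therefore lies in $H_2(U)=\pi_2(U)$. After adding a sphere to $D$ we have $[D+S]=x_{n+1}$. By Lemma~\ref{lem:algebra} there is an $a\in P_n^\perp$ with $\lambda(a,x_{n+1})=1$, that is, with $a\cdot D=1$.

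Suppose that some such $a$ has even square. Theorem~\ref{thm:disc}(1) replaces $D$ by a locally flat disc with simply connected complement. A tubular neighbourhood of this disc is a 2-handle attached along $\gamma$. Its framing is determined by the self-intersection of $[D+S]=x_{n+1}$, so it is the framing in the model. This embeds $B_{n+1}$ as required.

Suppose instead that every such $a$ has odd square. Then every element of $P_{n+1}^\perp$ has even square. So the homomorphism $y\mapsto\lambda(y,y)\bmod 2$ factors through $H/P_{n+1}^\perp=P_{n+1}^*$, and is represented by an element of $P_{n+1}$. Thus $\lambda$ is odd and has a characteristic vector, and by Definition~\ref{def:model} the vector $x_1$ is characteristic. This forces $n=0$, since otherwise $a$ would be orthogonal to $x_1$ and have even square.

It remains to embed the first handle in this case. Take an immersed disc $D_0$ in $U$ representing $x_1$ and bounded by the unknot. Arrange that its double points have signed count zero, and pair them by Whitney discs as in Theorem~\ref{thm:disc}(2), without regard to the parity. For a knot in $S^3$ and such a disc in $D^4$, the parity is the Arf invariant of the knot~\cite{Ma}, \cite[\S10.8]{FQ}. So if the parity for $D_0$ is odd, we can make it even by boundary summing with a disc for the trefoil inside a small ball. By Theorem~\ref{thm:disc}(2), one knot $J'$ among the unknot and the trefoil bounds a locally flat disc in the class $x_1$, with simply connected complement. The $\lambda(x_1,x_1)$-trace of $J'$ then lies in $M$, so
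\[
\lambda(x_1,x_1)+8\Arf(J')=\rho(M)=\lambda(x_1,x_1)+8\Arf(J).
\]
Hence $J'=J$, and $B_1$ embeds as required.
\end{proof}

\section{Extending homeomorphisms over compact regions}\label{sec:compact}

We recall two theorems about a compact simply connected 4-manifold $C$. Put $P=H_2(C)$, identify $H_2(C,\partial C)$ with $P^*$, and let $j\colon P\to P^*$ be the adjoint of the intersection form. For a spin structure $s$ on $\partial C$, let $c(s)\in P/2P$ be Poincar\'e dual to the relative class $w_2(C,s)$.

\begin{theorem}[Boyer {\cite[Theorem 0.7]{B}}]\label{thm:boyer}
Let $C$ and $C'$ be compact and simply connected, with nonempty connected boundaries and $\ks(C)=\ks(C')$. Let $f\colon\partial C\to\partial C'$ be a homeomorphism and $\Lambda\colon H_2(C)\to H_2(C')$ an isometry. Suppose that:
\begin{enumerate}
\item $\Lambda$ restricts to $f_*$ on $H_2(\partial C)$;
\item $\partial\circ(\Lambda^*)^{-1}=f_*\circ\partial\colon H_2(C,\partial C)\to H_1(\partial C')$;
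\item $\Lambda c(s)=c(f_*s)$ for every spin structure $s$ on $\partial C$.
\end{enumerate}
Then $f$ extends to a homeomorphism $C\to C'$ inducing $\Lambda$.
\end{theorem}

Condition (3) expresses the vanishing of Boyer's obstruction $\theta(f,\Lambda)$; see~\cite[\S4]{B} and~\cite[\S7.2]{OP}.

A homeomorphism $F$ of $C$ that fixes $\partial C$ pointwise has a \emph{variation} $\Delta_F\colon P^*\to P$, defined by $[z]\mapsto[z-F(z)]$. If $C$ is spin, there is also a class $\Theta(F)\in H^1(C,\partial C;\Z/2)$, which compares a spin structure with its pullback rel.\ boundary. The class $\Theta$ is additive under composition and natural under extension by the identity. If $C$ is a region in $M$, then $F$, extended by the identity, acts on $H_2(M)$ by
\begin{equation}\label{eq:variation}
x\mapsto x-\Delta_F(x_C).
\end{equation}

\begin{theorem}[Orson--Powell {\cite[Theorem A and \S7.1]{OP}}]\label{thm:OP}
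Let $C$ be compact and simply connected, with any number of boundary components, and put
\[
\mathcal{V}=\{\Delta\colon P^*\to P\mid\Delta+\Delta^*=\Delta j\Delta^*\}.
\]
If $C$ is not spin, $F\mapsto\Delta_F$ is a bijection $\pi_0\Homeo^+(C,\partial C)\to\mathcal{V}$. If $C$ is spin, $F\mapsto(\Theta(F),\Delta_F)$ is a bijection onto $H^1(C,\partial C;\Z/2)\times\mathcal{V}$.
\end{theorem}

For connected boundary, surjectivity is due to Saeki~\cite{S}. The next proposition shows that the hypotheses of Boyer's theorem hold automatically when the isometry is defined on an ambient manifold.

\begin{proposition}\label{prop:fill}
Let $C\subseteq M$ and $C'\subseteq M'$ be compact simply connected regions in admissible manifolds. Suppose all components of $A=M-C$ and $A'=M'-C'$ are simply connected. Let $g\colon A\to A'$ be a homeomorphism, and let $\varphi\colon H_2(M)\to H_2(M')$ be an isometry that restricts to $g_*$ on $H_2(A)$.
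\begin{enumerate}
\item If $\ks(C)=\ks(C')$, then $g$ extends to a homeomorphism $M\to M'$ inducing $\varphi$.
\item Let $A_0$ be a component of $A$, and suppose all ends of $M-A_0$ are spin. Form $N$ and $N'$ by replacing $A_0$ and $g(A_0)$ with the same compact simply connected manifold, using $g$ to match the boundaries. If $\rho(N)=\rho(N')$, then $\ks(C)=\ks(C')$.
\end{enumerate}
\end{proposition}

\begin{proof}
Each component of $A$ has connected boundary, since $M$ is simply connected. As in~\cite[\S3.2]{OP}, we first drill arcs to make $\partial C$ connected. Choose disjoint arcs in $C$ from one boundary component to each of the others, and arcs in $C'$ with the corresponding endpoints. Transfer tubular neighbourhoods of these arcs to $A$ and $A'$, and extend $g$ over them. This preserves the hypotheses. So for (1) we may assume that $A$ and $\partial C$ are connected.

By Lemma~\ref{lem:split}, $H_2(C)=H_2(A)^\perp$. Hence $\varphi$ restricts to an isometry $\Lambda\colon H_2(C)\to H_2(C')$. Also $H_2(A,\partial A)=H_2(M)/H_2(C)$, so an element of this group is determined by its pairing with $H_2(A)$. The same holds in $M'$. It follows that for all $x\in H_2(M)$,
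\begin{equation}\label{eq:pieces}
(\varphi x)_{C'}=(\Lambda^*)^{-1}x_C,\qquad(\varphi x)_{A'}=g_*x_A .
\end{equation}

We check the conditions of Theorem~\ref{thm:boyer} for $f=g|_{\partial C}$. Condition (1) holds because $\partial C\subseteq A$. Condition (2) follows from \eqref{eq:pieces}, since $\partial x_C=-\partial x_A$ and $x\mapsto x_C$ is onto. For condition (3), $w_2(M)$ is the sum of the images of $w_2(A,s)$ and $w_2(C,s)$. Thus
\[
\lambda_M(x,x)\equiv\langle w_2(A,s),x_A\rangle+\lambda_M(c(s),x)\pmod 2 .
\]
Compare this with the same formula for $\varphi x$ and $f_*s$. The left hand sides agree, and by \eqref{eq:pieces} so do the first terms on the right. Therefore $\varphi c(s)-c(f_*s)$ pairs trivially modulo $2$ with $H_2(M')$. It vanishes in $H_2(M';\Z/2)$ by unimodularity, and so in $H_2(C';\Z/2)$ by Lemma~\ref{lem:split}(2).

Thus $g$ extends to a homeomorphism $G\colon M\to M'$. The isometry $\chi=G_*^{-1}\varphi$ fixes $H_2(A)$ pointwise. So $\Id-\chi$ vanishes on $H_2(A)$ and takes values in $H_2(A)^\perp=P$. By Lemma~\ref{lem:split}(1), we can write $\chi(x)=x-\Delta(x_C)$ for some $\Delta\colon P^*\to P$. The inverse of $\chi$ is its adjoint, which is $x\mapsto x-\Delta^*(x_C)$. Expanding $\chi\chi^{-1}=\Id$ gives $\Delta+\Delta^*=\Delta j\Delta^*$. By Theorem~\ref{thm:OP} and \eqref{eq:variation}, $\chi$ is induced by a homeomorphism $F$ supported in $C$. Then $GF$ proves (1).

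For (2), suppose $\ks(C)\neq\ks(C')$. Apply (1) to $C\#{*\CP^2}$ and $C'\#\CP^2$, with the isometry $\varphi\oplus\Id$. The resulting homeomorphism extends $g$, so it gives $N\#{*\CP^2}\cong N'\#\CP^2$. This contradicts \eqref{eq:rho}.
\end{proof}

\section{Manifolds with many ends and proof of Theorem~\ref{thmC}}\label{sec:ends}

\subsection{Drilling out trees}

Smooth an admissible manifold $M$. Exhaust it by compact connected smooth regions $L_0\subseteq\Int L_1\subseteq\cdots$, chosen so that all components of $M-L_n$ are noncompact. Each such component has connected boundary, because $H_1(M)=0$. Place a vertex in $L_0$ and one in each component of each $L_{n+1}-L_n$. Join them by disjoint edges, one crossing each component of each $\partial L_n$. The result is a properly embedded tree $\mathcal{T}$ with space of ends $E_M$.

Let $Z\subseteq E_M$ be nonempty and clopen. For large $n$ it is the set of ends of a union $M_n(Z)$ of components of $M-L_n$. A \emph{$Z$-tree} is a piecewise smooth, properly embedded, locally finite tree $T$ in $M$ such that $T\cap(M-L_n)=\mathcal{T}\cap M_n(Z)$ for large $n$. Every connected open neighbourhood of $Z$ contains a $Z$-tree, obtained by joining the components of $\mathcal{T}\cap M_n(Z)$ with arcs. A \emph{forest} for a clopen partition $\mathcal{P}$ of $E_M$ is a disjoint union $\Gamma$ of $Z$-trees $T_Z$, one for each $Z\in\mathcal{P}$. Disjointness can be arranged by general position.

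\begin{lemma}\label{lem:drill}
The manifold $M\sm\Gamma$ is admissible, and $H_2(M\sm\Gamma)\to H_2(M)$ is an isomorphism. There is exactly one end $t_Z$ of $M\sm\Gamma$ for each $Z\in\mathcal{P}$. The subgroups $H(M_n(Z))$ form a basis for its topology. The end $t_Z$ is spin if and only if all ends in $Z$ are.
\end{lemma}

\begin{proof}
Removing a 1-complex does not change $\pi_0$ or $\pi_1$, and the inclusion of the complement is onto on $H_2$ with any coefficients. The kernel of $H_2(M\sm\Gamma)\to H_2(M)$ is generated by the linking spheres of the edges. For large $n$, the linking sphere at a point of $\Gamma\cap\partial L_n$ bounds the rest of that component of $\partial L_n$. Every other linking sphere is homologous to a signed sum of such spheres, because each $T_Z$ is a tree. So the kernel is zero.

For large $n$, let $N_n(Z)$ be the union of $M_n(Z)$ with a thin regular neighbourhood of the finite tree $T_Z\cap L_n$. This is a boundary connected sum of a ball with the components of $M_n(Z)$. Its fundamental group is the free product of theirs, and its second homology is the direct sum of theirs. Let the regular neighbourhoods shrink as $n$ increases. Then the connected sets $N_n(Z)\sm T_Z$ are neighbourhood bases for the ends of $M\sm\Gamma$. The remaining assertions follow from the first sentence of the proof, applied to $N_n(Z)$.
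\end{proof}

If $(h,\varphi)$ is an isomorphism of invariants and we drill forests for $\mathcal{P}$ and $h(\mathcal{P})$, then $\varphi$ takes the topology of $t_Z$ to that of $t_{h(Z)}$. Indeed, let $U'$ be a neighbourhood of $h(Z)$. Each $e\in Z$ has a neighbourhood $U_e$ with $\varphi H(U_e)\subseteq H(U')$. By compactness of $Z$, for large $n$ each component of $M_n(Z)$ lies in some $U_e$. So $\varphi H(M_n(Z))\subseteq H(U')$. The same argument applies to $\varphi^{-1}$.

\subsection{Simply connected neighbourhoods of ends}

\begin{definition}
A noncompact simply connected region $V$ with connected boundary is \emph{cushioned} if it lies in the interior of a region $V^+$ with connected boundary such that $V^+-V$ is compact and simply connected.
\end{definition}

We regard $V^+$ as part of the data. When we ask for cushioned regions to be small, or disjoint, or contained in some set, we ask this of the $V^+$.

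\begin{lemma}\label{lem:cushion}
Let $M$ be admissible.
\begin{enumerate}
\item If $V_1,\dots,V_r$ are disjoint cushioned regions in the interior of a simply connected region $U$, possibly $M$ itself, then $U-\bigcup V_j$ is simply connected.
\item Each isolated end has arbitrarily small cushioned neighbourhoods.
\item Outside any compact set there are finitely many disjoint cushioned regions that together contain all the ends.
\item There is an exhaustion by compact simply connected regions $K_0\subseteq\Int K_1\subseteq\cdots$ such that all components of $M-K_n$ and of $K_m-K_n$, for $m>n$, are simply connected.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The region $U-\bigcup V_j^+$ is connected. Both $V_j^+$ and $V_j^+-V_j$ are simply connected, so by van Kampen's theorem gluing in either has the same effect on its fundamental group.

(2) If $M$ has one end, it is a model or a punctured closed manifold, by Section~\ref{sec:oneend}. The claim then follows from Definition~\ref{def:model}(2), or from the standard collar. In general, take a connected region whose only end is the given one, and glue a compact manifold to its boundary. The result is one-ended and simply connected at infinity, so its fundamental group is finitely generated. Surgery on finitely many circles makes it admissible without changing the end.

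(3) Choose a partition fine enough to have a forest outside the compact set. Apply (2) to the ends $t_Z$ of its complement. If $V$ is a small cushioned neighbourhood of $t_Z$, then $V\cup T_Z$ is a region of $M$ with the same boundary. It is simply connected by general position, and so it is cushioned.

(4) Apply (3) repeatedly, letting $K_n$ be the complement of the interiors of the $n$th family. Now use (1).
\end{proof}

\subsection{Homeomorphisms near an isolated end}

\begin{lemma}\label{lem:germ}
Let $e$ and $e'$ be isolated ends of admissible manifolds $M$ and $M'$. Let $\varphi\colon H_2(M)\to H_2(M')$ be an isometry taking $\tau_e$ to $\tau_{e'}$. Then there is a homeomorphism $g$, from a region $V_0$ with sole end $e$ onto a region with sole end $e'$, that induces $\varphi$ on $H_2(V_0)$. If $e$ is not spin, there are two such homeomorphisms $g_0,g_1$ with $\delta(g_0V_0,g_1V_0)=1$.
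\end{lemma}

We call $g$ a \emph{germ} of $\varphi$ at $e$. Both conclusions persist when $V_0$ is shrunk.

\begin{proof}
Choose cushioned regions $V'$ and $V$, with sole ends $e'$ and $e$, such that $S:=\varphi H_2(V)\subseteq H_2(V')$. Lemma~\ref{lem:split} applies to these regions and to their complements, by Lemma~\ref{lem:cushion}(1). Cap off $V'$ with a compact simply connected manifold, obtaining a one-ended admissible manifold $N'$. We will cap off $V$ so as to obtain the same form.

The group $H_2(N')/S$ is finitely generated, since $S$ contains $H_2(V'')$ for a smaller cushioned neighbourhood $V''$ of $e'$. It is torsion-free, since $H_2(N')/H_2(V')$ and $H_2(M')/S$ are. Lift a basis to elements $x_1,\dots,x_k\in H_2(N')$. By Lemma~\ref{lem:split}(1) there are $y_i\in H_2(M')$ with $(y_i)_{V'}=(x_i)_{V'}$. Put $z_i=(\varphi^{-1}y_i)_V$. Then
\[
z_i\cdot a=\lambda_{N'}(x_i,\varphi a)\qquad\text{for all }a\in H_2(V).
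\]
By Lemma~\ref{lem:handles}, we can attach $k$ handles to $V$ and obtain a manifold $\widehat V$ with an isometry $\psi\colon H_2(\widehat V)\to H_2(N')$ that extends $\varphi$.

We claim that $\partial\widehat V$ is a homology sphere. It suffices to show that $H_2(\widehat V)\to H_2(\widehat V,\partial\widehat V)$ is onto. As in Lemma~\ref{lem:unimodular}, a relative class $z$ is determined by the functional it defines on $H_2(\widehat V)$. This functional vanishes on classes supported sufficiently near $e$. So, transported by $\psi$, it vanishes on $H_2(V'')$ for a small cushioned neighbourhood $V''$ of $e'$. By Lemma~\ref{lem:split}, $H_2(N')/H_2(V'')=H_2(N'-V'')^*$. The functional is therefore given by pairing with an element of $H_2(N'-V'')\subseteq H_2(N')$. This proves the claim.

Cap off $\widehat V$ with a contractible manifold. We obtain a one-ended admissible manifold $N$ and an isometry $\psi\colon H_2(N)\to H_2(N')$. Let $Q_0=\CP^2$ and $Q_1=*\CP^2$, and form connected sums away from $V$ and $V'$. By Theorem~\ref{thmA} and \eqref{eq:rho}, for at least one $i$ the isometry $\psi\oplus\Id$ is induced by a homeomorphism $N\#Q_i\to N'\#\CP^2$. Its restriction $g_i$ to a small neighbourhood $V_0$ of $e$ has image in $\Int V'$ and induces $\varphi$.

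If $e$ is not spin, there is no characteristic vector, so both values of $i$ work. The invariants $\ks((N\#Q_i)-V_0)$ differ for $i=0,1$. Hence so do the invariants $\ks(V'-g_iV_0)$.
\end{proof}

\begin{proposition}\label{prop:extend}
Let $M=A\cup U$ and $M'=A'\cup U'$ be admissible, each being the union of two simply connected regions along a connected boundary. Suppose $U$ and $U'$ have finitely many ends $e_1,\dots,e_r$ and $e'_1,\dots,e'_r$, with $r\geq1$. Let $\varphi\colon H_2(M)\to H_2(M')$ be an isometry taking each $\tau_{e_j}$ to $\tau_{e_j'}$, and let $g\colon A\to A'$ be a homeomorphism inducing $\varphi$ on $H_2(A)$. Suppose one of the following holds.
\begin{enumerate}
\item The end $e_1$ is not spin.
\item All $e_j$ are spin, and $\rho(D\cup U)=\rho(D\cup_g U')$ for some compact simply connected manifold $D$ glued along $\partial U$.
\end{enumerate}
Then $g$ extends to a homeomorphism that induces $\varphi$ and takes $e_j$ to $e'_j$. The extension can be chosen to agree with any prescribed germs of $\varphi$ near $e_2,\dots,e_r$.
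\end{proposition}

\begin{proof}
Choose germs $g_j$ at all the $e_j$, including any prescribed ones. Restrict them to disjoint cushioned regions $V_j\subseteq\Int U$ whose images are disjoint cushioned regions in $\Int U'$. Then $C=U-\bigcup V_j$ and $C'=U'-\bigcup g_jV_j$ are compact and simply connected, by Lemma~\ref{lem:cushion}(1). In case (1), Lemma~\ref{lem:germ} lets us choose $g_1$ so that $\ks(C)=\ks(C')$. In case (2), this equality holds by Proposition~\ref{prop:fill}(2). Now apply Proposition~\ref{prop:fill}(1) to $g\sqcup g_1\sqcup\dots\sqcup g_r$.
\end{proof}

\subsection{The proof of Theorem~\ref{thmC}}

\begin{proof}[Proof of Theorem~\ref{thmC}]
The condition is necessary because $\rho$ is a homeomorphism invariant. Suppose that it holds, and let $(h,\varphi)$ be an isomorphism of invariants.

A \emph{stage} consists of a clopen partition $\mathcal{P}$ of $E_M$, forests $\Gamma=\bigcup T_Z$ and $\Gamma'=\bigcup T'_Z$ for $\mathcal{P}$ and $h(\mathcal{P})$, and a homeomorphism $f\colon M\sm\Gamma\to M'\sm\Gamma'$ that induces $\varphi$ and takes each $t_Z$ to $t_{h(Z)}$. For the one-element partition, Lemma~\ref{lem:drill} and Theorem~\ref{thmA} provide a stage, since drilling does not change $\rho$.

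We explain how to refine a stage. Choose disjoint cushioned neighbourhoods $U_Z^\circ$ of the ends $t_Z$, as small as we like. Put
\[
U_Z=U_Z^\circ\cup T_Z,\qquad U'_Z=f(U^\circ_Z)\cup T'_Z .
\]
These are simply connected regions of $M$ and $M'$. Fix $Z$ and a clopen partition $Z=Z_1\sqcup\dots\sqcup Z_r$. Replace $T_Z$ by disjoint $Z_j$-trees in $\Int U_Z$, and $T'_Z$ by disjoint $h(Z_j)$-trees in $\Int U'_Z$. If the partition is fine enough, the new trees can be chosen to miss any given compact sets.

We apply Proposition~\ref{prop:extend} to the complements of the new forests. The region $A$ is $(M\sm\Gamma)-U_Z^\circ$, which is simply connected by Lemma~\ref{lem:cushion}(1), and $g=f|_A$. The region $U$ is $U_Z$ with the new trees removed. The topologies at the new ends correspond, by the observation after Lemma~\ref{lem:drill}. If $Z$ contains an end that is not spin, number the $Z_j$ so that this end lies in $Z_1$. Then case (1) applies. Otherwise
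\[
\rho(D\cup U_Z)=\rho(D\cup U_Z^\circ)=\rho(D\cup_f f(U_Z^\circ))=\rho(D\cup_f U'_Z).
\]
Drilling the new trees does not change these values, so case (2) applies. Treating each $Z\in\mathcal{P}$ in turn gives a new stage. Its homeomorphism agrees with $f$ on the compact region $M-\bigcup U_Z$.

Iterate this to obtain stages $(\mathcal{P}_n,\Gamma_n,\Gamma'_n,f_n)$ and compact regions $R_n=M-\bigcup_{Z\in\mathcal{P}_n}U_Z$. Choose the partitions with mesh tending to zero. For $n\geq1$, choose $\Gamma_n$ and $\Gamma_n'$ to miss the $n$th terms of fixed compact exhaustions of $M$ and $M'$. We can then choose the $U_Z^\circ$ so small that $\Int R_n$ contains $R_{n-1}$, and the interiors of $R_n$ and $f_n(R_n)$ contain those $n$th terms.

We have $f_m=f_n$ on $R_n$ for $m\geq n$. So the $f_n$ define a homeomorphism $f_\infty\colon M\to M'$. It induces $\varphi$, since every class is supported in some $R_n$. It takes each $U_Z$ to $U'_Z$, so it induces $h$ on ends.
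\end{proof}

\section{Isotopies and proof of Theorems~\ref{thmB} and~\ref{thmD}}\label{sec:isotopy}

Fix an admissible $M$ and an exhaustion $(K_n)$ as in Lemma~\ref{lem:cushion}(4), and put $K_{-1}=\emptyset$. Call $f\in\Homeo^+(M)$ a \emph{Torelli} homeomorphism if it acts trivially on $H_2(M)$ and on $E_M$.

\begin{lemma}\label{lem:cutoff}
Let $f$ be Torelli, and let $V$ be a component of $M-K_n$, for $n\geq 0$, with set of ends $Z$.
\begin{enumerate}
\item If all ends in $Z$ are spin, then $\kappa_f(Z)=0$.
\item If $\kappa_f(Z)=0$, there is a Torelli homeomorphism $f_V$ that agrees with $f$ on $M-V$, and with the identity on $V$ outside a compact set.
\end{enumerate}
In particular $\kappa_f\in\mathcal{F}(M)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cushion}(3), there are disjoint cushioned regions $W_i\subseteq\Int V\cap\Int f(V)$ that together contain the ends in $Z$. The regions $C=V-\bigcup W_i$ and $C'=f(V)-\bigcup W_i$ are compact and simply connected, and $\kappa_f(Z)=\ks(C)+\ks(C')$. Let $g$ be $f$ on the simply connected region $A_0=M-V$, and the identity on the $W_i$. Take $\varphi=\Id$.

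Part (2) is now Proposition~\ref{prop:fill}(1). Part (1) is Proposition~\ref{prop:fill}(2), because $f$ itself gives a homeomorphism $N\to N'$. Finally, every clopen set of ends is a finite disjoint union of sets $Z$ of the kind considered.
\end{proof}

\begin{proposition}\label{prop:injective}
A Torelli homeomorphism $f$ with $\kappa_f=0$ is isotopic to the identity.
\end{proposition}

\begin{proof}
Suppose that $f$ is the identity on $K_n$, for some $n\geq-1$. We will isotope it rel.\ $K_n$ to be the identity on $K_{n+1}$.

Define $k$ to be $f$ on $K_{n+1}$, and $f_V$ on each component $V$ of $M-K_{n+1}$. Then $k$ is a compactly supported homeomorphism. It is Torelli, because $f^{-1}k$ is the product of the homeomorphisms $f^{-1}f_V$. Choose $m>n+1$ so that $k$ is supported in $K_m-K_n$.

By Lemma~\ref{lem:split} applied to $K_m-K_n$, the maps
\[
H_2(M)\to\bigoplus_X H_2(X,\partial X)\qquad\text{and}\qquad\bigoplus_X H_2(X)\to H_2(M)
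\]
are respectively surjective and injective. Here $X$ runs over the components of $K_m-K_n$. So \eqref{eq:variation} shows that $k|_X$ has zero variation for every $X$.

Suppose that $X$ is spin, and let $X_1,\dots,X_s$ be the components of $X\cap(M-K_{n+1})$. These are simply connected and spin. The group $H^1(X,\partial X;\Z/2)$ is generated by the coboundaries of the components of $\partial X$, and any one of these can be omitted. All but at most one of the components lie in $\partial K_m$, and so in the boundary of some $X_i$. Therefore
\[
\bigoplus_i H^1(X_i,\partial X_i;\Z/2)\to H^1(X,\partial X;\Z/2)
\]
is onto. By Theorem~\ref{thm:OP}, there are homeomorphisms of the $X_i$ rel.\ boundary with zero variation and any prescribed $\Theta$. Precomposing $k$ with these, we arrange that $\Theta(k|_X)=0$. The new $k$ still agrees with $f$ on $K_{n+1}$. It is still Torelli, so it still has zero variation on each $X$.

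By Theorem~\ref{thm:OP}, each $k|_X$ is now isotopic to the identity rel.\ boundary. Hence $f$ is isotopic rel.\ $K_n$ to $k^{-1}f$. This is the identity on $K_{n+1}$, and is again Torelli with zero flux.

Start with $n=-1$, and perform these isotopies in succession on time intervals that accumulate at $1$. Each $K_n$ is fixed pointwise from some time onwards. So the concatenation extends to an isotopy on $[0,1]$ ending at the identity.
\end{proof}

\begin{proposition}\label{prop:surjective}
Every $\mu\in\mathcal{F}(M)$ is the flux of a Torelli homeomorphism.
\end{proposition}

\begin{proof}
Run the proof of Theorem~\ref{thmC} with $M'=M$ and $(h,\varphi)=(\Id,\Id)$, making the following choices. Consider a refinement $Z=Z_1\sqcup\dots\sqcup Z_r$. For each $j\geq2$ such that $Z_j$ contains an end that is not spin, use Lemma~\ref{lem:germ} to choose a germ $g_j\colon V_j\to g_jV_j$ at $t_{Z_j}$ with
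\[
\delta(V_j\cup T_{Z_j},\,g_jV_j\cup T'_{Z_j})=\mu(Z_j).
\]
Prescribe these germs in Proposition~\ref{prop:extend}, shrinking the $V_j$ as needed. At the next refinement, choose $U^\circ_{Z_j}$ inside $V_j$.

The limit $f$ is Torelli, and takes $V_j\cup T_{Z_j}$ to $g_jV_j\cup T'_{Z_j}$. So $\kappa_f(Z_j)=\mu(Z_j)$ for these $j$. If $Z_j$ consists of spin ends, both sides vanish, by Lemma~\ref{lem:cutoff}. Hence $\kappa_f$ and $\mu$ agree on $Z_2,\dots,Z_r$. If they agree on $Z$, then by additivity they agree on $Z_1$ too. They both vanish on $E_M$, so by induction they agree on every member of every $\mathcal{P}_n$. Each clopen set is a union of members of some $\mathcal{P}_n$, so $\kappa_f=\mu$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thmB} and~\ref{thmD}]
Isotopic homeomorphisms have the same action on homology and on ends. The resulting homomorphism to $\mathcal{A}(M)$ is onto, by Theorem~\ref{thmC}. By Section~\ref{sec:flux} and Lemma~\ref{lem:cutoff}, the flux is a homomorphism from its kernel to $\mathcal{F}(M)$. This is bijective by Propositions~\ref{prop:injective} and~\ref{prop:surjective}, which proves Theorem~\ref{thmD}.

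If $M$ has one end, then $\mathcal{F}(M)=0$, and every isometry is induced by a homeomorphism by Theorem~\ref{thmA}. This proves Theorem~\ref{thmB}.
\end{proof}

\section{Proofs of the corollaries}\label{sec:applications}

\begin{proof}[Proof of Corollary~\ref{corE}]
For a diffeomorphism, the regions in the definition of the flux can all be chosen smooth. So the flux vanishes, and Theorem~\ref{thmD} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corF}]
By~\cite{AKL}, $M_\infty$ has a circle action with quotient $\R^3$. The action is free away from its fixed points, which project to a divergent sequence. The preimage of $\R^3$, or of the exterior of a large ball, is simply connected: away from the fixed points its fundamental group is generated by an orbit, and this orbit contracts to a fixed point. So $M_\infty$ is admissible with one end.

Up to sign, its intersection form is the lattice $A_\infty$ of finitely supported integer sequences with sum zero. Its \emph{roots}, the vectors of square $2$, are the $e_i-e_j$ for $i\neq j$. The lattice is even and definite, so in any orthogonal splitting each root lies in one summand. The roots span, and any two are joined by a chain of roots with consecutive products nonzero. Thus $A_\infty$ is indecomposable. A closed summand of $M_\infty$ is therefore simply connected with $H_2=0$, and so is $S^4$ by~\cite{F}.

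The maximal sets of roots with all pairwise products $1$ are the sets $R_i=\{e_i-e_j\mid j\neq i\}$ and their negatives. For $i\neq j$, the set $R_i$ is disjoint from $R_j$, and $R_i\cap(-R_j)=\{e_i-e_j\}$. Hence an isometry, after multiplication by $-1$ if necessary, permutes the $R_i$. It is then the corresponding permutation of coordinates. So $\Aut(A_\infty)=\{\pm1\}\times\Sym(\mathbb{N})$, and Theorem~\ref{thmB} applies.
\end{proof}

\begin{lemma}\label{lem:indefinite}
Suppose a unimodular form $(H,\lambda)$ contains positive definite and negative definite subgroups of arbitrarily large rank. If $\lambda$ is even, it is a countably infinite orthogonal sum of hyperbolic planes. If it has no characteristic vector, it is a countably infinite orthogonal sum of copies of $\langle1\rangle\oplus\langle-1\rangle$.
\end{lemma}

\begin{proof}
Let $x\in H$ be primitive. We find a unimodular plane that contains $x$ and an isotropic vector. Call $z$ a dual if $\lambda(x,z)=1$. Duals exist by Lemma~\ref{lem:algebra}. If there is no characteristic vector, some element of $x^\perp$ has odd square, since otherwise $0$ or $x$ would be characteristic. In that case there are duals with squares of both parities.

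Choose a finite rank summand $P$ containing $x$ and a dual of each available parity. Choose a finite rank subgroup $Q\supseteq P$ that maps onto $P^*$. The group $Q^\perp$ has finite corank, so it contains a nondegenerate indefinite subgroup of rank at least five. By Meyer's theorem it contains a primitive isotropic vector $v$. Choose $w$ with $\lambda(v,w)=1$, and subtract an element of $Q$ so that $w\in P^\perp$. Pick a dual $z\in P$ with $\lambda(z,z)\equiv\lambda(w,w)\bmod 2$. For a suitable integer $k$, the dual $z'=z+w+kv$ is isotropic. Then $\langle x,z'\rangle$ is the required plane.

This plane is an orthogonal summand, and its complement satisfies the same hypotheses. Enumerate $H$, and at the $i$th step choose the plane to contain the component of the $i$th element in the current complement. This expresses $H$ as an orthogonal sum of planes, each hyperbolic or isometric to $\langle1\rangle\oplus\langle-1\rangle$. If there is no characteristic vector, infinitely many are of the second kind. These absorb the others, since the sum of $\langle1\rangle$ and a hyperbolic plane is $\langle1\rangle\oplus\langle1\rangle\oplus\langle-1\rangle$.
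\end{proof}

\begin{proof}[Proof of Corollary~\ref{corG}]
The orientation preserving deck transformations form an infinite group, which can move any compact cycle off any compact set. Translating cycles of positive and of negative square gives definite subgroups of both signs and of arbitrarily large rank. If $c$ is characteristic, then any class has a translate orthogonal to $c$, and so has even square. Thus the form is either even or has no characteristic vector. Now apply Lemma~\ref{lem:indefinite} and Theorem~\ref{thmA}(1).
\end{proof}

\end{document}
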